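\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\g{{\mathfrak g}}
\newcommand\calH{{\mathcal H}}
\newcommand\calD{{\mathcal D}}
\newcommand\calQ{{\mathcal Q}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\e{\varepsilon}

\begin{document}
\title[Gaudin spectra and minimal two-spheres]
{Irreducibility of Gaudin spectra and of spaces of minimal two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of the Gaudin model is irreducible for the
standard representations of $\mathfrak{sp}_{2n}$, $\mathfrak{so}_{2n+1}$
and $G_2$. It follows that the linearly full harmonic maps
$S^2\to S^{2n}$ of given area, taken up to sign, form an irreducible
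variety, as do the linearly full almost complex two-spheres of given
area in $S^6$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S^{2n}$ be the unit sphere of ${\mathbb R}^{2n+1}$. A nonconstant
harmonic map $S^2\to S^{2n}$ is a branched minimal immersion, and its
area is $4\pi d$ for an integer $d$. It is called linearly full if its
image lies in no hyperplane. Let $X$ be the variety of isotropic
$n$-planes of $\CC^{2n+1}$. By Calabi \cite{Calabi} and Barbosa
\cite{Barbosa}, the linearly full harmonic maps of area $4\pi d$
correspond, up to sign, to the full holomorphic maps $\PP^1\to X$ of
degree $d$ which are tangent to a certain distribution. These form a
quasi-projective variety $\calH_d$, nonempty for $d\geq n(n+1)/2$.

For $n=2$, Verdier \cite{Verdier} and Loo \cite{Loo} determined the
dimension and the irreducible components of the space of harmonic maps.
For arbitrary $n$, Guest and Ohnita \cite{GO} and Kotani \cite{Kotani}
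proved connectedness for the space of all harmonic maps of given area,
including those which are not full. More recently, Fern\'andez
\cite{Fe1} proved that $\calH_d$ has dimension $2d+n^2$, as Bolton and
Woodward had conjectured. He also showed in \cite{Fe2} that the
analogous variety for $G_2$, which parametrizes the linearly full almost
complex two-spheres of $S^6$, has dimension $d+8$. These results do not
give the number of irreducible components. To our knowledge it had not
been determined for $n\geq3$ or for $G_2$, outside the lowest degrees.

We show that there is only one component. The main step is a statement
of representation theory. Let $\g$ be a simple Lie algebra and $V$ an
irreducible representation. The Gaudin Hamiltonians
$$
H_i=\sum_{j\neq i}\frac{\Omega_{ij}}{z_i-z_j}
$$
are commuting operators on the multiplicity spaces of $V^{\otimes m}$.
As the points $z_i$ move, their joint eigenvalues describe a finite
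cover of the configuration space, the Gaudin spectrum. For the standard
representation of $\mathfrak{sl}_n$, Mukhin, Tarasov and Varchenko
\cite{MTV} described the spectrum by means of a Schubert cell. In types
$B$ and $C$, the cell is replaced by a variety of self-dual spaces of
polynomials \cite{LMV}, which is given by equations and no longer by a
parametrization. We prove that the spectrum is irreducible for the
minuscule representation of $\mathfrak{sp}_{2n}$ and for the
quasi-minuscule representations of $\mathfrak{so}_{2n+1}$ and $G_2$.
The link with $\calH_d$ comes from the description of the Gaudin
eigenvalues by opers for the Langlands dual group, due to Feigin,
Frenkel, Reshetikhin and Rybnikov \cite{FFR,Frenkel,Rybnikov}.

The paper is arranged as follows. Section 2 collects known facts on
horizontal curves. The results (Theorems 3.1 and 3.2) are stated in
Section 3.

In Section 4, we let the points $z_i$ separate at different scales. The
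sheets of the spectrum are then indexed by paths in the dominant
chamber. Paths which differ at one vertex are joined by a plane curve,
the spectrum of a model with four points. Such degenerations are
familiar from \cite{AFV} and \cite{HKRW}. The idea of proving
irreducibility by exchanging combinatorially labelled sheets along a
boundary goes back at least to Eisenbud and Harris \cite{EH}.

The plane curves are studied in Sections 5--7. The essential point is
Lemma 5.2. A relation of the kind used by Nazarov \cite{Nazarov} for
Brauer algebras shows that the curve, whatever its degree, is birational
to an irreducible double cover of the line. This settles all the curves
in the classical types, and enough of them in type $G_2$.

Section 8 shows that the resulting exchanges connect all the paths. In
Section 9 we check that a general point of each component of $\calH_d$
has only ramification of the smallest type, and we finish the proofs.

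\section{Notation}

The ground field is $\CC$, and varieties are reduced. The pair $(\g,V)$
is one of the following, with $n\geq1$:
\begin{itemize}
\item[(B)] $\g=\mathfrak{so}_{2n+1}$ and $V=\CC^{2n+1}$;
\item[(C)] $\g=\mathfrak{sp}_{2n}$ and $V=\CC^{2n}$;
\item[(G)] $\g$ is of type $G_2$ and $V$ is irreducible of dimension $7$.
\end{itemize}
We write $V(\lambda)$ for the simple module of highest weight $\lambda$,
$\omega$ for the highest weight of $V$, and $\rho$ for the sum of the
fundamental weights.

In cases (B) and (C), we write $\lambda=\sum\lambda_a\e_a$ and
$|\lambda|=\sum\lambda_a$. The invariant form is normalized so that the
$\e_a$ are orthonormal.

In case (G), the short roots have square length $2$. We write $(a,b)$
for $a\omega+b\omega'$, where $\omega'$ is the highest root, and we put
$|(a,b)|=a+2b$. The nonzero weights of $V$ are the short roots
$\pm(1,0)$, $\pm(-1,1)$, $\pm(2,-1)$. For $\lambda=(a,b)$, the products
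of $\lambda+\rho$ with the three positive ones are
\begin{equation}\tag{1.1}
2a+3b+5,\qquad a+3b+4,\qquad a+1 .
\end{equation}
The product of a weight with a long root lies in $3\ZZ$.

Two dominant weights $\lambda,\kappa$ are \emph{adjacent} if $V(\kappa)$
occurs in $V(\lambda)\otimes V$. This relation is symmetric. We use the
tensor product rule for minuscule and quasi-minuscule representations,
see \cite{Littelmann} and \cite[Lemme 10.2]{NP}, in the following form.

\begin{lemma}
The module $V(\lambda)\otimes V$ is multiplicity free. Distinct dominant
weights are adjacent if and only if their difference is a weight of $V$.
The weight $\lambda$ is adjacent to itself if and only if we are in case
{\rm(B)} with $\lambda_n>0$, or in case {\rm(G)} with $\lambda=(a,b)$ and
$a>0$.
\end{lemma}

A \emph{path} of length $m$ is a sequence $\kappa^0,\dots,\kappa^m$ of
dominant weights in which consecutive terms are adjacent. Put
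$c(\lambda)=(\lambda,\lambda+2\rho)$. The \emph{content} of a step from
$\lambda$ to $\kappa=\lambda+\alpha$ is
$$
y(\lambda,\kappa)=\tfrac12\bigl(c(\kappa)-c(\lambda)\bigr)
=(\lambda+\rho,\alpha)+\tfrac12(\alpha,\alpha).
$$
We shall often use that $\kappa+\rho$ is orthogonal to no root when
$\kappa$ is dominant.

\begin{lemma}
The steps starting from a given weight have distinct contents. In cases
{\rm(B)} and {\rm(C)}, the squares of these contents are distinct and
different from $1/4$.
\end{lemma}

\begin{proof}
Let $\ell=\lambda+\rho$. In cases (B) and (C), the coordinates of
$\kappa+\rho$ are distinct and at least $1/2$ for every dominant
$\kappa$. So a step $\e_a$ has content $\ell_a+1/2\geq1$, a step $-\e_b$
has content $1/2-\ell_b\leq-1$, and the zero step has content $0$. If
the first two were opposite, $\ell+\e_a$ would have two equal
coordinates.

In case (G), the difference of two distinct short roots is a nonzero
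multiple of a root, so nonzero steps have distinct contents. If a step
$\alpha\neq0$ had content $0$, we would have $(\ell,\alpha)=-1$ and
$(\ell+\alpha,\alpha)=1$. This is impossible, as $\ell$ and
$\ell+\alpha$ lie in the same open chamber.
\end{proof}

Let $\Omega\in\g\otimes\g$ be the tensor dual to the invariant form. It
acts on $V(\kappa)\subset V(\lambda)\otimes V(\mu)$ by
$(c(\kappa)-c(\lambda)-c(\mu))/2$. On $V\otimes V$, let $\sigma$ be the
flip and $e_1$ the invariant projector onto the trivial summand. In
cases (B) and (C), we have
\begin{equation}\tag{1.2}
\Omega=\sigma-(\dim V)\,e_1 .
\end{equation}
Here $\sigma e_1=e_1$ in case (B) and $\sigma e_1=-e_1$ in case (C).

In case (G), $c(V)=12$, and $\Omega$ acts on the summands of dimensions
$27$, $14$, $7$, $1$ by $2$, $0$, $-6$, $-12$. Hence
\begin{equation}\tag{1.3}
\Omega=1+\sigma-6e_7-14e_1 ,
\end{equation}
where $e_7$ is the projector onto $V\subset\Lambda^2V$.

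For dominant $\lambda,\mu$ and $m\geq1$, put
$$
E_m(\lambda,\mu)=\Hom_\g\bigl(V(\mu),V(\lambda)\otimes V^{\otimes m}\bigr).
$$
The tensor factors are numbered from $0$ to $m$. Let $Z_m$ be the space
of $m$-tuples of distinct nonzero complex numbers, and put $z_0=0$. The
operators
$$
H_i(z)=\sum_{0\leq j\leq m,\ j\neq i}\frac{\Omega_{ij}}{z_i-z_j},
\qquad 1\leq i\leq m,
$$
commute on $E_m(\lambda,\mu)$. The \emph{Gaudin spectrum}
$\Sigma_m(\lambda,\mu)\subset Z_m\times\CC^m$ is the closed subvariety
of pairs $(z,h)$ such that $H_i(z)v=h_iv$ for all $i$ and some $v\neq0$.

\section{Horizontal curves}

In this section we are in case (C) or (G). Let $G$ be the adjoint group
whose root system is dual to that of $\g$, so that $G=SO_{2n+1}$ or
$G=G_2$. Let $B$ be a Borel subgroup and $\beta_1,\dots,\beta_r$ the
simple roots. The coweights of $G$ are the weights of $\g$.

The tangent bundle of $G/B$ contains a direct sum $\bigoplus L_i$ of
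line bundles, one for each simple root. A \emph{Frenet curve} is a
morphism $f:\PP^1\to G/B$ tangent to $\bigoplus L_i$ such that no
component of $df$ vanishes identically. Its \emph{ramification} at $x$
is the dominant coweight $\lambda_x$ such that the $i$-th component
vanishes at $x$ to order $\langle\beta_i,\lambda_x\rangle$. Thus
\begin{equation}\tag{2.1}
\deg f^*L_i=2+\sum_x\langle\beta_i,\lambda_x\rangle .
\end{equation}

For $G=SO_{2n+1}$, let $X$ be the variety of isotropic $n$-planes
$U\subset\CC^{2n+1}$, with the distribution $\calD=\Hom(U,U^\perp/U)$.
For $G=G_2$, let $X$ be the quadric of isotropic lines of $\CC^7$, with
its invariant distribution $\calD$ of rank $2$. A morphism
$\psi:\PP^1\to X$ is \emph{horizontal} if it is tangent to $\calD$, and
\emph{full} if the subspaces $\psi(x)$ span $\CC^{2n+1}$, respectively
$\CC^7$. We denote by $\calH_d$ the variety of full horizontal morphisms
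of degree $d$ with respect to the ample generator of $\mathrm{Pic}\,X$.

The projection $G/B\to X$ identifies Frenet curves with full horizontal
curves, the inverse being given by osculating flags. For $SO_{2n+1}$, one
puts $U_n=\psi$ and takes for $U_{k-1}$ the kernel of the derivative
$U_k\to\CC^{2n+1}/U_k$. This map has rank at most one, and it is not
identically zero, since otherwise $\psi$ would lie in the constant
subspace $U_k^\perp$. For $G_2$, one has $G/B=\PP(\calD)$ and one takes
the tangent direction of $\psi$.

The degree of $\psi^*\calD$ is $2d$ in the first case and $d$ in the
second. The sum of the roots occurring in $\calD$ is $\sum i\beta_i$ in
the first case. In the second it is $2\beta_1+\beta_2$, where $\beta_1$
is short. Hence (2.1) gives the Pl\"ucker formula
\begin{equation}\tag{2.2}
\sum_x|\lambda_x|=m,\qquad\text{where}\quad
m=\begin{cases}2d-n(n+1)&\text{if }G=SO_{2n+1},\\
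d-6&\text{if }G=G_2.\end{cases}
\end{equation}
The only dominant $\lambda$ with $|\lambda|=1$ is $\omega$. A point with
ramification $\omega$ is called \emph{simple}.

The first of the two results we need is the twistor correspondence. We
refer to \cite{Calabi,Barbosa,Fe1} for its first part and to
\cite{Bryant,Fe2} for its second.

\begin{theorem}
\begin{enumerate}
\item Let $G=SO_{2n+1}$ and let $\pi:X\to S^{2n}$ be the twistor
fibration. The map $(\psi,\pm)\mapsto\pm\pi\circ\psi$ is a bijection
from $\calH_d\times\{\pm\}$ onto the set of linearly full harmonic maps
$S^2\to S^{2n}$ of area $4\pi d$.
\item Let $G=G_2$. Composition with the twistor fibration $X\to S^6$ is
a bijection from $\calH_d$ onto the set of linearly full almost complex
maps $S^2\to S^6$ of area $4\pi d$.
\end{enumerate}
\end{theorem}

A $G$-orbit of Frenet curves is the same thing as a $G$-oper on $\PP^1$
with regular singularities, of residues given by the $\lambda_x$, and
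trivial monodromy; see \cite{Frenkel}. The Gaudin algebra of \cite{FFR}
is a commutative algebra of operators containing the $H_i$. The second
result is the theorem of Rybnikov \cite{Rybnikov}, applied with trivial
weight at infinity, together with the formula of \cite{Frenkel} for the
eigenvalues of the $H_i$.

\begin{theorem}
Let $z_1,\dots,z_k\in\CC$ be distinct and let
$\lambda^1,\dots,\lambda^k$ be dominant. The $G$-orbits of Frenet curves
with ramification $\lambda^i$ at $z_i$, and unramified elsewhere on
$\PP^1$, are in bijection with the joint eigenvalues of the Gaudin
algebra on $\bigl(\bigotimes V(\lambda^i)\bigr)^\g$. Up to a fixed
normalization, the eigenvalue of $H_i$ is the residue at $z_i$ of the
quadratic coefficient of the oper.
\end{theorem}

In particular, the number of these orbits is at most the dimension of
the space of invariants, and the eigenvalue of $H_i$ depends
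algebraically on the curve and on the points.

\section{The main statements}

\begin{theorem}
Let $\lambda,\mu$ be dominant weights with $E_m(\lambda,\mu)\neq0$. In
case {\rm(G)}, assume that $\lambda=0$. Then the Gaudin spectrum
$\Sigma_m(\lambda,\mu)$ is irreducible.
\end{theorem}

\begin{theorem}
\begin{enumerate}
\item For $G=SO_{2n+1}$ and $d\geq n(n+1)/2$, the variety $\calH_d$ is
irreducible, of dimension $2d+n^2$.
\item For $G=G_2$ and $d=6$ or $d\geq8$, the variety $\calH_d$ is
irreducible, of dimension $d+8$.
\end{enumerate}
In both cases, the curves whose ramification points are all simple are
dense.
\end{theorem}

The dimensions are those found by Fern\'andez. They are recovered in the
course of the proof.

\begin{corollary}
For $d\geq n(n+1)/2$, the space of linearly full harmonic maps
$S^2\to S^{2n}$ of area $4\pi d$, with the $C^\infty$ topology, has
exactly two connected components. They are exchanged by the antipodal
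map. For $d=6$ or $d\geq8$, the space of linearly full almost complex
maps $S^2\to S^6$ of area $4\pi d$ is connected.
\end{corollary}

\section{Degeneration}

Put $q_i=z_i/z_{i+1}$ for $1\leq i<m$, and $q_{ij}=q_i\cdots q_{j-1}$
for $i<j$. The operators $J_i=z_iH_i+c(V)/2$ depend only on $q$:
$$
J_i(q)=\frac{c(V)}2+\Omega_{0i}
+\sum_{1\leq j<i}\frac{\Omega_{ji}}{1-q_{ji}}
-\sum_{j>i}\frac{q_{ij}\,\Omega_{ij}}{1-q_{ij}} .
$$
They are regular, and commute, on the open set $T\subset\CC^{m-1}$ where
no $q_{ij}$ equals $1$. Let
$\bar\Sigma_m(\lambda,\mu)\subset T\times\CC^m$ be the variety of their
joint eigenvalues. Then $\Sigma_m(\lambda,\mu)$ is the product of
$\CC^\times$ with the open part of $\bar\Sigma_m(\lambda,\mu)$ where no
$q_i$ vanishes. It is therefore enough to prove that
$\bar\Sigma_m(\lambda,\mu)$ is irreducible.

By Lemma 1.1, decomposing the tensor product one factor at a time gives
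a basis $(v_\chi)$ of $E_m(\lambda,\mu)$. It is indexed by the paths
$\chi=(\kappa^0,\dots,\kappa^m)$ from $\lambda$ to $\mu$, and
$$
J_i(0)\,v_\chi=y(\kappa^{i-1},\kappa^i)\,v_\chi .
$$
Let $p_\chi$ be the corresponding point of $\bar\Sigma_m(\lambda,\mu)$
above $q=0$. By Lemma 1.2, these points are distinct.

\begin{lemma}
Each $p_\chi$ lies on exactly one irreducible component of
$\bar\Sigma_m(\lambda,\mu)$, and each component contains some $p_\chi$.
A general fibre over $T$ has $\dim E_m(\lambda,\mu)$ points.
\end{lemma}

\begin{proof}
A general linear combination of the $J_i(0)$ has simple eigenvalues. So
above a small neighbourhood of $0$, the variety is a disjoint union of
graphs of holomorphic maps, one through each $p_\chi$. This gives the
first and the last assertion.

The projection to $T$ is finite. By simultaneous triangularization,
$\det(u-\sum\xi_iJ_i(q))$ is a product of linear forms
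$u-\sum\xi_ih_i$, where $h$ runs through the joint eigenvalues with
multiplicities. These eigenvalues therefore depend continuously on $q$.
Thus, for any dense open subset of $T$, every point of the spectrum is a
limit of points lying above that subset. It follows that every component
dominates $T$. Being finite over $T$, it meets the fibre above $0$.
\end{proof}

We write $\chi\sim\chi'$ if $p_\chi$ and $p_{\chi'}$ lie on the same
component. This is an equivalence relation. It holds as soon as some
irreducible subvariety contains both points. We have to show that all
paths are equivalent.

On $E_2(\nu,\mu)$, put $Y=\Omega_{01}+c(V)/2$, and consider the plane
curve
$$
C(\nu,\mu):\qquad \det(u-Y-t\,\Omega_{12})=0 .
$$
Above $t=0$, it has one smooth point $u=y(\nu,\kappa)$ for each $\kappa$
adjacent to both $\nu$ and $\mu$. We call the germ of the curve at this
point the \emph{branch} $\kappa$.

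\begin{lemma}
\begin{enumerate}
\item Suppose that $\chi$ and $\chi'$ differ only in their $k$-th
vertices $\kappa$ and $\kappa'$, with $0<k<m$. If the branches $\kappa$
and $\kappa'$ belong to the same component of
$C(\kappa^{k-1},\kappa^{k+1})$, then $\chi\sim\chi'$.
\item Suppose that $\chi$ and $\chi'$ have the same vertex
$\kappa^{m-1}=\kappa$, and that $\bar\Sigma_{m-1}(\lambda,\kappa)$ is
irreducible. Then $\chi\sim\chi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $q_i=0$ for $i\neq k$, and put $t=q_k/(q_k-1)$, which runs
through $\CC\setminus\{1\}$. Then $J_i=J_i(0)$ for $i\neq k,k+1$, and
$$
J_k=J_k(0)+t\,\Omega_{k,k+1},\qquad
J_{k+1}=J_{k+1}(0)-t\,\Omega_{k,k+1}.
$$
The paths which agree with $\chi$ away from the $k$-th vertex span a
stable subspace isomorphic to $E_2(\kappa^{k-1},\kappa^{k+1})$. On it,
$J_k$ is $Y+t\Omega_{12}$, while $J_k+J_{k+1}$ and the other $J_i$ are
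constant scalars. Hence the part $t\neq1$ of
$C(\kappa^{k-1},\kappa^{k+1})$ embeds in $\bar\Sigma_m(\lambda,\mu)$,
and the given component passes through $p_\chi$ and $p_{\chi'}$.

(2) Take $q_{m-1}=0$. The paths through $\kappa^{m-1}=\kappa$ span a
stable subspace isomorphic to $E_{m-1}(\lambda,\kappa)$. On it, $J_m$ is
a constant scalar and $J_1,\dots,J_{m-1}$ are the operators of the
smaller model. Hence $\bar\Sigma_{m-1}(\lambda,\kappa)$ embeds as a
subvariety containing both points.
\end{proof}

The sum $\Omega_{01}+\Omega_{02}+\Omega_{12}$ is a scalar on
$E_2(\nu,\mu)$. If $\sigma$ is the flip of the two factors $V$, this
reads
\begin{equation}\tag{4.1}
Y+\sigma Y\sigma+\Omega_{12}=s,\qquad
s=\tfrac12\bigl(c(\mu)-c(\nu)\bigr).
\end{equation}
In particular $\sigma$ conjugates $Y+t\Omega_{12}$ into
$s-Y-(1-t)\Omega_{12}$. So $C(\nu,\mu)$ is stable under the involution
\begin{equation}\tag{4.2}
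(t,u)\mapsto(1-t,\,s-u).
\end{equation}

\section{Two pencils}

In this section, $y$ is a diagonal matrix with entries $y_a$, and
$\sigma$ is a matrix of the same size with $\sigma^2=1$.

\begin{lemma}
Suppose that the size is $2$, that $y+\sigma y\sigma+\sigma$ is a
scalar, and that $y_1-y_2\notin\{0,\pm1\}$. Then $\det(u-y-t\sigma)$ is
irreducible in $\CC[t,u]$.
\end{lemma}

\begin{proof}
If $s$ is the scalar, then $y\sigma+\sigma y+1=s\sigma$, whence
$(2y_a-s)\sigma_{aa}=-1$. If $\sigma_{12}\sigma_{21}$ were zero, we
would have $\sigma_{aa}=\pm1$ and so $y_1-y_2\in\{0,\pm1\}$. Thus
$\sigma_{12}\sigma_{21}\neq0$, and the discriminant
$$
\bigl(y_1-y_2+t(\sigma_{11}-\sigma_{22})\bigr)^2
+4t^2\sigma_{12}\sigma_{21}
$$
is not a square in $\CC[t]$.
\end{proof}

\begin{lemma}
Let $\epsilon=\pm1$, and let $K$ be a matrix of rank one and trace $N$
such that
$$
\sigma K=K\sigma=\epsilon K,\qquad y+\sigma y\sigma+\sigma-K=0 .
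$$
Suppose that $N\notin\{0,2\epsilon\}$, and that the $y_a^2$ are distinct
and different from $1/4$. Then $\det\bigl(u-y-t(\sigma-K)\bigr)$ is
irreducible in $\CC[t,u]$.
\end{lemma}

\begin{proof}
Write $K=ww^*$, with $w$ a column and $w^*$ a row. We have $w^*w=N$,
$\sigma w=\epsilon w$ and $w^*\sigma=\epsilon w^*$. Multiplying the
given relation by $\sigma$, and then placing it between $w^*$ and $w$,
gives respectively
\begin{equation}\tag{5.1}
y\sigma+\sigma y=\epsilon K-1,\qquad 2w^*yw=N^2-\epsilon N .
\end{equation}
The first identity says that
$(y_a+y_b)\sigma_{ab}=\epsilon w_aw_b^*-\delta_{ab}$. Suppose that
$w_a=0$. Then $\sigma_{ab}=0$ for $b\neq a$, so $\sigma_{aa}=\pm1$, and
$2y_a\sigma_{aa}=-1$ contradicts $y_a^2\neq1/4$. The same argument
applies to $w^*_a$. Hence $K_{aa}\neq0$ for all $a$.

Fix $a$. For small $t$, let $u=u(t)$ be the eigenvalue of
$y+t(\sigma-K)$ with $u(0)=y_a$. Since $w_a^*\neq0$, it has an
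eigenvector $v=v(t)$ with $w^*v=1$. Thus
\begin{equation}\tag{5.2}
(y+t\sigma-u)\,v=t\,w .
\end{equation}
Put
$$
x=u^2-t^2+t,\qquad k=u+\epsilon t-\epsilon,\qquad l=u-\epsilon t .
$$
We have $x(0)=y_a^2$ and $u'(0)=\sigma_{aa}-K_{aa}$, so that
$$
x'(0)=2y_a(\sigma_{aa}-K_{aa})+1=(\epsilon-2y_a)K_{aa}\neq0 .
$$
Hence $x$ is not constant, and $y^2-x$ is invertible for small $t\neq0$.

Apply $y+t\sigma+u$ to (5.2). By (5.1), the result is
$$
(y^2-x)\,v=t\,(y+k)\,w .
$$
Introduce the rational functions
$$
A(x)=w^*(y^2-x)^{-1}w,\qquad B(x)=w^*y\,(y^2-x)^{-1}w ,
$$
which do not depend on $a$. The last equation gives $w^*v=t(B+kA)$ and
$w^*yv=t(N+xA+kB)$. On the other hand $w^*v=1$, and applying $w^*$ to
(5.2) gives $w^*yv=l+tN$. Therefore
$$
t(B+kA)=1,\qquad t(xA+kB)=l .
$$
Subtract $l$ times the first equation from the second. As
$x-kl=\epsilon u$ and $l-k=\epsilon(1-2t)$, we obtain the first of the
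following equations. The second is obtained by substituting it into
$t(B+kA)=1$:
\begin{equation}\tag{5.3}
uA=(1-2t)B,\qquad t(1-t)(2B-\epsilon A)=1 .
\end{equation}

As $x\to\infty$, we have by (5.1)
$$
A\sim-\frac Nx,\qquad 2B-\epsilon A\sim-\frac{N(N-2\epsilon)}x .
$$
So $A\neq0$, and $R=1/(2B-\epsilon A)$ has a simple pole at infinity.
Consequently $1-4R$ is not a square in $\CC(x)$, and
$$
F=\CC(x)[t]/(t^2-t+R)
$$
is a field. By (5.3), each index $a$ defines an embedding of $F$ into
the field of germs of meromorphic functions of $t$. This embedding sends
$t$ to $t$, and the fixed element $(1-2t)B/A$ to $u(t)$. All the roots
of the determinant therefore have the same minimal polynomial over
$\CC(t)$. These roots are distinct and the determinant is monic in $u$,
so it is irreducible.
\end{proof}

\section{Four points: the classical types}

\begin{proposition}
In cases {\rm(B)} and {\rm(C)}, the curve $C(\nu,\mu)$ is irreducible
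whenever $E_2(\nu,\mu)\neq0$.
\end{proposition}

\begin{proof}
Suppose that $\nu=\mu$. Then $s=0$, and $K=(\dim V)e_1$ acts on
$E_2(\mu,\mu)$ with rank one and trace $\dim V$. By (1.2), (4.1) and
Lemma 1.2, we may apply Lemma 5.2 to $y=Y$, with $\epsilon=1$ in case
(B) and $\epsilon=-1$ in case (C).

Suppose that $\nu\neq\mu$. Then $e_1$ acts by zero, and
$\Omega_{12}=\sigma$. Up to order, there is only one way to write
$\mu-\nu=\alpha+\beta$ as a sum of two weights of $V$. If there is only
one path, the curve is a line. Otherwise $\alpha\neq\beta$, and the
steps can be taken in either order. By Lemma 5.1, it suffices to check
that the two initial contents do not differ by $\pm1$. Put
$\ell=\nu+\rho$.

If $\alpha$ and $\beta$ are nonzero, then $\delta=\alpha-\beta$ is a
root and the difference is $(\ell,\delta)$. The numbers
$(\ell+\alpha,\delta)=(\ell,\delta)+1$ and
$(\ell+\beta,\delta)=(\ell,\delta)-1$ are both nonzero, as required.

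If $\beta=0$, we are in case (B) and the difference is
$(\ell,\alpha)+1/2$. It equals $\pm1$ only if $(\nu+\rho,\alpha)=1/2$ or
$(\mu+\rho,\alpha)=-1/2$. Then $\nu_n=0$ or $\mu_n=0$, and one of the
two zero steps is forbidden.
\end{proof}

\section{Four points: type $G_2$}

In this section we are in case (G).

\begin{proposition}
If $\nu\neq\mu$ and $E_2(\nu,\mu)\neq0$, the curve $C(\nu,\mu)$ is
irreducible.
\end{proposition}

\begin{proof}
Put $\ell=\nu+\rho$ and $\gamma=\mu-\nu$. The projector $e_1$ acts by
zero. If $\gamma$ is twice a short root, there is only one path.

If $\gamma$ is a long root, $e_7$ also acts by zero, and
$\Omega_{12}=1+\sigma$. We have $\gamma=\alpha+\beta$ for a unique pair
of short roots. If both orders of the steps are allowed, we apply Lemma
5.1 as in the preceding proof, using the root $\delta=\alpha-\beta$, for
which $(\alpha,\delta)=1$ and $(\beta,\delta)=-1$.

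Suppose finally that $\gamma$ is a short root. Then $K=6e_7$ has rank
one and trace $6$, and $\sigma K=-K$. By (1.3) and (4.1), the relation
of Lemma 5.2 holds for $y=Y-(s-1)/2$, with $\epsilon=-1$. The pencils
$y+t(\sigma-K)$ and $Y+t\Omega_{12}$ differ by a scalar which is affine
in $t$. So it only remains to check the hypothesis on the $y_a$.

Write $\gamma=\alpha+\beta$ with $\alpha,\beta$ short, and put
$p=(\ell,\alpha)$ and $q=(\ell,\beta)$. Then $s-1=p+q$. The possible
pairs of steps, and the corresponding eigenvalues of $2y$, are
$$
\begin{array}{c|c|c|c}
\alpha,\ \beta&\beta,\ \alpha&\gamma,\ 0&0,\ \gamma\\ \hline
2+p-q&2-p+q&2+p+q&-p-q .
\end{array}
$$
We consider only those which do define paths. Their values are distinct
by Lemma 1.2.

None of the values is $\pm1$. Indeed, $\alpha-\beta$ is a long root, so
$p-q\in3\ZZ$. Moreover $p-q+3=(\ell+\alpha,\alpha-\beta)$ is nonzero if
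the first path exists. This settles the first value, and the second by
symmetry. The last two values are $(\mu+\rho,\gamma)$ and
$-(\nu+\rho,\gamma)$. By (1.1), they can be $\pm1$ only when the
corresponding zero step is forbidden.

No two of the values are opposite. The first two add up to $4$, and the
last two to $2$. The first and the third add up to
$2(\ell+\alpha,\alpha)\neq0$. The first and the fourth add up to $2-2q$,
and $q=1$ would forbid the zero step at $\nu$. The remaining cases
follow by symmetry.
\end{proof}

For $\nu=\mu$, the following partial result will suffice.

\begin{lemma}
Let $\mu=(a,b)$ with $a\geq1$.
\begin{enumerate}
\item The branches $\mu\pm\omega$ of $C(\mu,\mu)$ are not lines.
\item If $a=1$ and $b\geq1$, the branch $(0,b+1)$ is not a line.
\item The curve $C(\omega,\omega)$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operators $Y$ and $\Omega_{12}$ are self-adjoint for the
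Hermitian product defined by a compact form. Normalize the basis
$(v_\kappa)$ to be orthonormal. The coefficient of $t^2$ in the branch
$\kappa$ is
$$
\sum_{\kappa'\neq\kappa}
\frac{|\langle\Omega_{12}v_\kappa,v_{\kappa'}\rangle|^2}
{y(\mu,\kappa)-y(\mu,\kappa')} .
$$
For $\kappa=\mu\pm\omega$, the content is the largest or the smallest
one, so all the denominators have the same sign. If the branch is a
line, $v_\kappa$ is therefore an eigenvector of $\Omega_{12}$. It is
then either parallel or orthogonal to the image of $e_1$, which is a
spectral projector of $\Omega_{12}$.

Under the isomorphism
$E_2(\mu,\mu)\cong\mathrm{End}_\g(V(\mu)\otimes V)$, the $v_{\kappa'}$
become multiples of the projectors onto the summands, and the image of
$e_1$ becomes the line spanned by the identity. A generator of this line
thus has all its coordinates nonzero, and there are at least two of
them. This is a contradiction.

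(2) By (1.1), the contents of the steps from $\mu$ are
$$
3b+8,\quad 3b+6,\quad 3,\quad 0,\quad -3b-4,\quad -3b-6 .
$$
The second belongs to $(0,b+1)$ and the last to $\mu-\omega$. Suppose
that the curve contains a line $u=3b+6+ct$. Then $c$ is an eigenvalue of
$\Omega_{12}$. By (4.2), the curve also contains the line
$u=-3b-6-c+ct$.

For $c=2$, this is impossible because $-3b-8$ is not a content. For
$c=0$, it contradicts (1). The eigenvalues $-6$ and $-12$ are simple, so
for these the two parallel lines must coincide. This gives $-c=6b+12$,
which contradicts $b\geq1$.

(3) On $E_2(\omega,\omega)=\Hom_\g(V,V^{\otimes3})$, consider
$$
\Phi(u,t_1,t_2,t_3)=
\det(u-t_1\Omega_{01}-t_2\Omega_{02}-t_3\Omega_{12}).
$$
The three operators have sum $-12$. So $\Phi$ is obtained from the
equation of $C(\omega,\omega)$ by homogenization and a linear change of
variables, and it suffices to prove that $\Phi$ is irreducible.

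The polynomial $\Phi$ is symmetric in the $t_i$, and $\Phi(u,1,0,0)$ has
the simple roots $2,0,-6,-12$. A factor of $\Phi$ which is monic in $u$
is thus determined by its value at $t=(1,0,0)$. Hence it is symmetric in
$t_2,t_3$, and in the same way in each pair of variables. If it has
degree $k$, it is of the form
$$
u^k-\tau\,(t_1+t_2+t_3)\,u^{k-1}+\cdots .
$$
Evaluation at $t=(1,1,1)$ gives $\tau=-4k$. Evaluation at $t=(1,0,0)$
shows that $\tau$ is a sum of $k$ distinct elements of $\{2,0,-6,-12\}$.
This is impossible for $k=1$ and for $k=2$.
\end{proof}

\section{Combinatorics}

\begin{lemma}
In cases {\rm(B)} and {\rm(C)}, any two paths of length $m$ from
$\lambda$ to $\mu$ are joined by a sequence of paths in which one
interior vertex is changed at a time.
\end{lemma}

\begin{proof}
In each of the following triples of consecutive vertices, the middle one
may be replaced as indicated:
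$$
\begin{array}{ll}
\kappa,\ \kappa-\e_a,\ \kappa-\e_a+\e_b\quad(a\neq b)
&\text{by }\kappa+\e_b,\\
\kappa,\ \kappa-\e_a,\ \kappa&\text{by }\kappa+\e_1,\\
\kappa,\ \kappa,\ \kappa+\e_b&\text{by }\kappa+\e_b,\\
\kappa,\ \kappa-\e_a,\ \kappa-\e_a&\text{by }\kappa,\\
\kappa,\ \kappa,\ \kappa&\text{by }\kappa+\e_1 .
\end{array}
$$
In the first line, $\kappa+\e_b$ is dominant because it is the
coordinatewise maximum of the two outer vertices. The zero steps created
in the third and fourth lines are allowed by Lemma 1.1.

Each replacement increases $\sum_i|\kappa^i|$. So we eventually reach a
path which rises from $\lambda$ to a weight $\nu$, makes at most one
zero step, and descends to $\mu$. The presence of the zero step is
determined by the parity of $m+|\lambda|-|\mu|$, and $|\nu|$ is then
determined as well.

The rising paths from $\lambda$ to $\nu$ are the linear extensions of
the partially ordered set of boxes of $\nu/\lambda$. (For half-integral
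weights, first subtract $1/2$ from all coordinates.) Any two linear
extensions are joined by exchanges of consecutive terms, each of which
changes one vertex. The same holds for the descent. It remains to bring
$\nu$ to a standard form.

Let $\nu^0$ be the coordinatewise maximum of $\lambda$ and $\mu$. If
there is a zero step and the coordinates are integers, include
$(1,\dots,1)$ in this maximum. Then $\nu\geq\nu^0$ coordinatewise.
Suppose that $\nu-\nu^0$ is not a multiple of $\e_1$, and let $a\geq2$
be the largest index with $\nu_a>\nu^0_a$. The weight $\eta=\nu-\e_a$ is
dominant, and $\eta\geq\nu^0$. We may therefore arrange that the top of
the path is $\eta,\nu,\eta$ or $\eta,\nu,\nu,\eta$.

Put $\nu'=\eta+\e_1$. In the first case, replace $\nu$ by $\nu'$. In the
second, $\eta_n>0$, and we pass successively to
$$
\eta,\nu,\eta,\eta;\qquad\eta,\nu',\eta,\eta;\qquad\eta,\nu',\nu',\eta .
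$$
After finitely many such operations, $\nu-\nu^0$ is a multiple of
$\e_1$. This determines $\nu$.
\end{proof}

In case (G), let $\Theta_j$ be the set of endpoints of the paths of
length $j$ starting at $0$. For $\kappa\neq0$, we have
\begin{equation}\tag{8.1}
\kappa\in\Theta_j\iff|\kappa|\leq j .
\end{equation}
Indeed, a step changes $|\kappa|$ by at most one. Conversely, $(a,b)$ is
reached by $a+b$ steps $(1,0)$ followed by $b$ steps $(-1,1)$, and this
path can be lengthened by repeating the vertex $\omega$.

Fix $m\geq3$ and $\mu\in\Theta_m$. Let $\Gamma$ be the graph whose
vertices are the elements of $\Theta_{m-1}$ adjacent to $\mu$. Two of
them are joined by an edge if, for some $\nu\in\Theta_{m-2}$, they are
branches of the same component of $C(\nu,\mu)$.

\begin{lemma}
The graph $\Gamma$ is connected.
\end{lemma}

\begin{proof}
For $\mu=0$ there is only one vertex. For $\mu=\omega$, take
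$\nu=\omega$ and use Lemma 7.2(3).

Now let $\mu=(a,b)$ with $|\mu|\geq2$. The weights adjacent to $\mu$ are
$(a-1,b)$, when $a\geq1$, and those of the first column below which are
allowed by Lemma 1.1.
$$
\begin{array}{l|l|l|l}
\kappa&\text{hypothesis}&\kappa'&\nu\\ \hline
(a+1,b-1)&a\geq1,\ b\geq1&(a-1,b)&(a,b-1)\\
(a-2,b+1)&a\geq2&(a-1,b)&(a-1,b)\\
(a+2,b-1)&b\geq1&(a+1,b-1)&(a+1,b-1)\\
(a,b)&a\geq1,\ b\geq1&(a+1,b-1)&(a+1,b-1)\\
(a,b)&a\geq2,\ b=0&(a-1,b)&(a-1,b)\\
(a+1,b)&b\geq1&(a+2,b-1)&(a+2,b-1)\\
(a-1,b+1)&a\geq2&(a,b)&(a-2,b+1)
\end{array}
$$
In each row, $\kappa$ and $\kappa'$ are adjacent to both $\nu$ and
$\mu$. Moreover $\nu\notin\{0,\mu\}$ and $|\nu|=|\kappa|-1$. If $\kappa$
is a vertex of $\Gamma$, then $\nu\in\Theta_{m-2}$ by (8.1). So
$\kappa'$ is also a vertex, and it is joined to $\kappa$ by Proposition
7.1.

The table thus connects every vertex to $(a-1,b)$ if $a\geq1$, and to
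$(1,b-1)$ if $a=0$, with at most one exception. The exception is
$\kappa=(a+1,0)$ when $b=0$, and $\kappa=(0,b+1)$ when $a=1$. If this
weight is a vertex, then $|\mu|=|\kappa|-1\leq m-2$, so we may take
$\nu=\mu$. By Lemma 7.2(1) and (2), the component of $C(\mu,\mu)$
containing the branch $\kappa$ has degree at least two in $u$. It
therefore contains another branch, and $\kappa$ is joined to one of the
vertices already treated.
\end{proof}

\section{End of the proofs}

\begin{proof}[Proof of Theorem 3.1]
In cases (B) and (C), all paths are equivalent by Lemma 8.1, Proposition
6.1 and Lemma 4.2(1). Lemma 4.1 then shows that
$\bar\Sigma_m(\lambda,\mu)$ is irreducible.

In case (G), we prove that $\bar\Sigma_m(0,\mu)$ is irreducible by
induction on $m$. For $m\leq2$ there is only one path. For $m\geq3$,
paths with the same vertex $\kappa^{m-1}$ are equivalent by Lemma
4.2(2). Suppose that $\kappa$ and $\kappa'$ are joined in $\Gamma$ by
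means of $\nu$. Choose a path of length $m-2$ from $0$ to $\nu$, and
extend it to $\mu$ through $\kappa$ and through $\kappa'$. The two
extensions are equivalent by Lemma 4.2(1). By Lemma 8.2, all paths are
equivalent.
\end{proof}

We now return to the notation of Section 2, with $m$ given by (2.2).

\begin{lemma}
The group $G$ acts on $\calH_d$ with finite stabilizers. Every
irreducible component of $\calH_d$ has dimension at least $m+\dim G$.
\end{lemma}

\begin{proof}
Let $\psi\in\calH_d$, and let $f$ be its Frenet curve. We first show
that no nonzero $\xi\in\mathrm{Lie}(G)$ belongs to all the Borel
subalgebras $f(x)$. Near an unramified point, write $f(x)=g(x)B$. Then
$g^{-1}g'$ is the sum of an element of $\mathrm{Lie}(B)$ and of a
principal nilpotent element $n_-(x)$ of height $-1$. The function
$\eta=\mathrm{Ad}(g)^{-1}\xi$ takes values in $\mathrm{Lie}(B)$ and
satisfies $\eta'=-[g^{-1}g',\eta]$. Its nonzero component of lowest
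height must therefore commute with $n_-$. This is impossible, because the
centralizer of $n_-$ lies in negative heights. The assertion on
stabilizers follows.

Let $\calQ=TX/\calD$. The dual of $\psi^*\calQ$ is a subbundle of the
trivial bundle with fibre $\mathrm{Lie}(G)$, and its fibre at $x$ lies
in the Borel subalgebra $f(x)$. By the above it has no nonzero section.
By Serre duality,
$$
H^1(\PP^1,\psi^*\calQ\otimes K_{\PP^1})=0 .
$$

As $X$ is homogeneous, the space of morphisms $\PP^1\to X$ is smooth at
$\psi$, of dimension $\dim X+\deg\psi^*TX$. For $\psi_1$ near $\psi$,
the spaces $H^0(\psi_1^*\calQ\otimes K_{\PP^1})$ form a vector bundle of
rank $\deg\psi^*\calQ-\mathrm{rk}\,\calQ$. The horizontal morphisms are
the zeros of the section given by $d\psi_1$, and fullness is an open
condition. So every component through $\psi$ has dimension at least
$$
\dim X+\mathrm{rk}\,\calQ+\deg\psi^*\calD .
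$$
For $SO_{2n+1}$, this is $n(n+1)/2+n(n-1)/2+2d=2d+n^2$. For $G_2$, it is
$5+3+d$. In both cases it equals $m+\dim G$.
\end{proof}

\begin{proof}[Proof of Theorem 3.2]
If $m=0$, then $\calH_d$ is a single $G$-orbit by (2.2) and Theorem 2.2.
Suppose that $m>0$. The hypotheses on $d$ ensure that
$E_m(0,0)=(V^{\otimes m})^\g$ is nonzero. Let $D$ be its dimension. By
Lemma 4.1, there is a dense open subset $Z\subset Z_m$, stable under
permutations, above which the fibres of $\Sigma_m(0,0)$ have $D$ points.

Let $\calH^\circ\subset\calH_d$ be the constructible set of curves with
$m$ simple ramification points which form an element of $Z$. By (2.2), a
curve has at most $m$ ramification points, and if it has exactly $m$
they are all simple. Only finitely many types of ramification occur.
Once the points and the types are fixed, there are finitely many
$G$-orbits of curves, by Theorem 2.2 applied after a change of
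coordinate on $\PP^1$. Hence
$$
\dim(\calH_d\setminus\calH^\circ)<m+\dim G .
$$

Let $\widetilde\calH$ be the variety of curves in $\calH^\circ$ together
with an ordering of their ramification points. Taking the eigenvalues of
the $H_i$ in Theorem 2.2 gives a surjective morphism
$$
\widetilde\calH\longrightarrow\Sigma_m(0,0)|_Z .
$$
Above a point of $Z$, the source consists of at most $D$ orbits of $G$,
while the target has $D$ points. Each fibre of the morphism is therefore
a single orbit. It is irreducible, and of dimension $\dim G$ by Lemma
9.1. By Theorem 3.1, the target is irreducible of dimension $m$.

It follows that $\widetilde\calH$ has dimension $m+\dim G$, and that it
has exactly one component of that dimension. The same then holds for
$\calH_d$. By Lemma 9.1, $\calH_d$ has no component of smaller
dimension. So it is irreducible, and $\calH^\circ$ is dense in it.
\end{proof}

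\begin{proof}[Proof of Corollary 3.3]
An irreducible complex variety is connected in the classical topology,
and composition with the twistor fibration is continuous. By Theorem
2.1, this proves the assertion on almost complex maps. It also shows
that the linearly full harmonic maps of area $4\pi d$ are the union of
two connected sets, exchanged by $\phi\mapsto-\phi$.

It remains to separate these two sets. Let $\phi$ be such a map. Outside
a finite subset of $S^2$, the vectors $\partial\phi,\dots,\partial^n\phi$
span an isotropic $n$-plane orthogonal to $\phi$ \cite{Calabi}. Their
real and imaginary parts, preceded by $\phi$, then form a basis of
${\mathbb R}^{2n+1}$. The orientation of this basis depends neither on
the local coordinate nor on the point. It is locally constant in $\phi$,
and it is reversed by $\phi\mapsto-\phi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFV} L. Aguirre, G. Felder and A. P. Veselov, \emph{Gaudin
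subalgebras and stable rational curves}, Compos. Math. 147 (2011).

\bibitem{Barbosa} J. L. M. Barbosa, \emph{On minimal immersions of $S^2$
into $S^{2m}$}, Trans. Amer. Math. Soc. 210 (1975).

\bibitem{Bryant} R. L. Bryant, \emph{Submanifolds and special structures
on the octonians}, J. Differential Geom. 17 (1982).

\bibitem{Calabi} E. Calabi, \emph{Minimal immersions of surfaces in
Euclidean spheres}, J. Differential Geom. 1 (1967).

\bibitem{EH} D. Eisenbud and J. Harris, \emph{Irreducibility and
monodromy of some families of linear series}, Ann. Sci. \'Ecole Norm.
Sup. 20 (1987).

\bibitem{FFR} B. Feigin, E. Frenkel and N. Reshetikhin, \emph{Gaudin
model, Bethe ansatz and critical level}, Comm. Math. Phys. 166 (1994).

\bibitem{Fe1} L. Fern\'andez, \emph{The dimension and structure of the
space of harmonic $2$-spheres in the $m$-sphere}, Ann. of Math. 175
(2012).

\bibitem{Fe2} L. Fern\'andez, \emph{The space of almost complex
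$2$-spheres in the $6$-sphere}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{Frenkel} E. Frenkel, \emph{Gaudin model and opers}, in Infinite
dimensional algebras and quantum integrable systems, Progr. Math. 237,
Birkh\"auser, 2005.

\bibitem{GO} M. A. Guest and Y. Ohnita, \emph{Group actions and
deformations for harmonic maps}, J. Math. Soc. Japan 45 (1993).

\bibitem{HKRW} I. Halacheva, J. Kamnitzer, L. Rybnikov and A. Weekes,
\emph{Crystals and monodromy of Bethe vectors}, Duke Math. J. 169
(2020).

\bibitem{Kotani} M. Kotani, \emph{Connectedness of the space of minimal
$2$-spheres in $S^{2m}(1)$}, Proc. Amer. Math. Soc. 120 (1994).

\bibitem{Littelmann} P. Littelmann, \emph{A Littlewood--Richardson rule
for symmetrizable Kac--Moody algebras}, Invent. Math. 116 (1994).

\bibitem{Loo} B. Loo, \emph{The space of harmonic maps of $S^2$ into
$S^4$}, Trans. Amer. Math. Soc. 313 (1989).

\bibitem{LMV} K. Lu, E. Mukhin and A. Varchenko, \emph{Self-dual
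Grassmannian, Wronski map, and representations of $\mathfrak{gl}_N$,
$\mathfrak{sp}_{2r}$, $\mathfrak{so}_{2r+1}$}, Pure Appl. Math. Q. 13
(2017).

\bibitem{MTV} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Schubert
calculus and representations of the general linear group}, J. Amer.
Math. Soc. 22 (2009).

\bibitem{Nazarov} M. Nazarov, \emph{Young's orthogonal form for Brauer's
centralizer algebra}, J. Algebra 182 (1996).

\bibitem{NP} B. C. Ng\^o and P. Polo, \emph{R\'esolutions de Demazure
affines et formule de Casselman--Shalika g\'eom\'etrique}, J. Algebraic
Geom. 10 (2001).

\bibitem{Rybnikov} L. Rybnikov, \emph{A proof of the Gaudin Bethe Ansatz
conjecture}, Int. Math. Res. Not. (2020).

\bibitem{Verdier} J.-L. Verdier, \emph{Applications harmoniques de $S^2$
dans $S^4$, II}, in Harmonic mappings, twistors, and $\sigma$-models,
World Scientific, 1988.

\end{thebibliography}

\end{document}
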